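\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumitem}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\STr}{STr}
\DeclareMathOperator{\SDet}{SDet}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cT}{\mathcal{T}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{rem}{Remark}[section]
\setlist[enumerate]{label=\roman*)}

\title{Mass Gap of the Orthogonal Wegner--Efetov\\ Sigma Model in Two Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that the supersymmetric non-linear sigma model of disordered electrons with orthogonal symmetry has a mass gap on the two-dimensional lattice at every coupling. The two-point function and all connected correlations of polynomial observables decay exponentially, at a rate independent of the volume and of the symmetry-breaking field. The proof rests on an exact hyperbolic Hubbard--Stratonovich transformation whose domain of integration is the target space of the sigma model itself. It exhibits the model as a limit of random scattering networks, whose conductance is shown to drop by a definite amount at every length scale.
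\end{abstract}

\section{Introduction}

Wegner \cite{We} proposed that the metal-insulator transition of disordered electrons is the spontaneous breaking of a non-compact symmetry. Sch\"afer and Wegner \cite{SW} derived the corresponding non-linear sigma model, and Efetov \cite{Ef} gave it its supersymmetric form. On a lattice it is a system of supermatrices $Q_x$, with $Q_x^2=1$, weighted by
\begin{equation}\label{weight}
 \exp\Big(-\frac12\sum_{\{x,y\}}\beta_{xy}\STr Q_xQ_y-\frac h2\sum_x\STr sQ_x\Big).
\end{equation}
The coupling $\beta_{xy}$ is a conductance, and the field $h>0$ plays the role of the imaginary part of the energy. The central prediction for time-reversal invariant systems without spin-orbit coupling, i.e.\ for orthogonal symmetry, is that there is no metal in two dimensions \cite{AALR,We,Ef}. However large the coupling, the correlation length should stay finite as $h\to0$.

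Two difficulties stand in the way. The first is the passage between \eqref{weight} and a random operator. Traditionally it consists of a hyperbolic Hubbard--Stratonovich (HS) transformation and a saddle-point approximation. M\"uller-Hill and Zirnbauer \cite{MZ} justified the HS step for general non-compact symmetry groups, and M.\ and T.\ Shcherbina \cite{SS} carried out the sigma-model limit for unitary symmetry. The second difficulty is that \eqref{weight} does not define a positive measure, so that even the Mermin--Wagner argument is unavailable. This is a real obstruction: the model with symplectic symmetry has the same form and is expected to be metallic at large coupling \cite{HLN}.

Rigorous work has therefore concentrated on one dimension \cite{SS} and on simpler target spaces. The $H^{2|2}$ model has positive marginals. It is localized at small coupling \cite{DS}, quasi-diffusive at large coupling in three dimensions \cite{DSZ}, and obeys power-law upper bounds in two dimensions \cite{KP,Sa}; see also \cite{DDF}. Very recently the mass gap of the planar $O(n)$ models was established \cite{O1,DHY}. The work closest to ours is the preprint \cite{O2}, which proves pure point spectrum for the planar Anderson model with uniform site potentials. It asserts neither exponential decay nor a bound on the localization length, and it does not concern sigma models.

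In this article we prove the prediction for the orthogonal model \eqref{weight} at all couplings. Several ideas come from earlier work. Our HS transformation is a version, for Cauchy matrices, of Zirnbauer's color-flavor transformation \cite{Z2}, and its proof follows his use of dual pairs. The scattering energy, the identity \eqref{energy}, and the plan of showing that this energy vanishes before passing to fractional moments are found in \cite{O2}. The fractional moment method is due to \cite{AM,AENSS}. The main new step is a quantitative loss of energy at each scale, uniform in the number of channels. The sigma model has infinitely many channels per site, so this uniformity is essential.

Section \ref{Results} defines the model and states the main theorem, followed by the two results from which it is deduced. Section \ref{Examples} lists some lattices to which it applies. The proof occupies section \ref{Proof}. Two routine estimates are deferred to the appendices.

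\section{Statement of result}\label{Results}

Fix $n\ge1$; Efetov's $8\times8$ supermatrices correspond to $n=1$. Let $V=V_+\oplus V_-$ be the orthogonal sum of two copies of $\mathbb C^{2n|2n}$, each with the supersymmetric bilinear form
\[
 (\psi,\psi)=\sum_{j=1}^{2n}\phi_j^2+2\sum_{j=1}^n\eta_j\eta_{j+n}.
\]
Let $s=\pm1$ on $V_\pm$, and let $\mathfrak g$ be the orthosymplectic Lie superalgebra of the form $(\cdot,s\,\cdot)$. Write $\mathfrak g=\mathfrak k\oplus\mathfrak p$, where $\mathfrak k$ commutes and $\mathfrak p$ anticommutes with $s$. The dimension of $\mathfrak p$ is $8n^2|8n^2$. The target space is the orbit of $s$,
\[
 Q=g_0\,e^{\xi}s\,e^{-\xi}g_0^{-1},\qquad g_0\in G_0=SO_0(2n,2n)\times USp(4n),
\]
where $\xi$ is the odd part of $\mathfrak p$ with Grassmann coordinates. Thus $Q^2=1$, $\STr Q=0$, and $Q$ is symmetric for $(\cdot,s\,\cdot)$.

This Riemannian symmetric superspace carries a $\mathfrak g$-invariant Berezin form $DQ$, unique up to a constant \cite{Z1}. In the parametrization above it is Haar measure on $G_0$ times $d\xi$ times a polynomial in $\xi$. We fix the constant as follows: in the coordinates $Q=e^Xse^{-X}$, $X\in\mathfrak p$, the form $DQ$ agrees at $X=0$ with the flat form for which $\int DX\,e^{-\STr X^2}=1$.

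Let $\Lambda$ be a finite set of sites, each with a position $\bar x\in\Z^2$. Several sites may share a position. Distances in $\Z^2$ refer to the maximum norm. The couplings $\beta_{xy}=\beta_{yx}\ge0$, $x\ne y$, are arbitrary subject to
\begin{equation}\label{couplings}
 \beta_{xy}=0\ \text{ if }|\bar x-\bar y|>1,\qquad
 \sum_{x:\,\bar x=z}\ \sum_y\beta_{xy}\le\beta\quad\text{for all }z\in\Z^2 .
\end{equation}
We write $\langle F\rangle$ for the integral of $F$ times \eqref{weight} against $\prod_xDQ_x$. Let $q_x$ be the matrix element of $Q_x$ between the first even basis vectors of $V_+$ and $V_-$. The function $\langle q_xq_y\rangle$ is the retarded-advanced correlator, the sigma-model counterpart of the mean squared Green function. Throughout, $c$ and $C$ denote positive absolute constants.

\begin{thm}\label{main}
There is a constant $C$ such that, with $m=\exp(-(2+\beta)^C)$, the following holds for all $n$, $\beta$, $h>0$, and all $\Lambda$ and couplings obeying \eqref{couplings}.
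\begin{enumerate}
\item $\langle1\rangle=1$, $\ \langle q_xq_y\rangle\ge0$, and $\sum_y\langle q_xq_y\rangle=1/h$.
\item $\langle q_xq_y\rangle\le C(2+\beta)^{1/4}\,h^{-1}e^{-m|\bar x-\bar y|}$.
\item If $F$ and $F'$ are polynomials in the entries of $(Q_x)_{x\in X}$ and $(Q_x)_{x\in X'}$ respectively, then
\[
 |\langle FF'\rangle-\langle F\rangle\langle F'\rangle|\le C'e^{-m\dist(\bar X,\bar X')}.
\]
The constant $C'$ depends on $n,\beta,h$ and the two polynomials. It does not depend on $\Lambda$, the couplings, or the sites at which the polynomials are evaluated.
\end{enumerate}
\end{thm}

Thus $h\langle q_xq_y\rangle$ is a probability distribution in $y$, and it stays exponentially concentrated near $x$ as $h\to0$. Summing ii) gives the vanishing of the Kubo conductivity.

\begin{cor}
For $\Lambda\subset\Z^2$ one has $h^2\sum_y|x-y|^2\langle q_xq_y\rangle\le C_\beta\,h$, uniformly in $\Lambda$, $x$ and $h$.
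\end{cor}

\begin{rem}
The one-loop renormalization group predicts a mass of order $e^{-\mathrm{const}\cdot\beta}$. Our lower bound does not reach this order.
\end{rem}

The first ingredient is the HS transformation. Give each site $N_x$ colors. To each color $a$ attach a vector $\Psi_a$ in $V$ with real even components and Grassmann odd components, and normalize $\int D\Psi_a\,e^{-(\Psi_a,\Psi_a)/2}=1$. Let $Q$ act as $Q_x$ on the colors of $x$. Let $K_x$ be independent real symmetric $N_x\times N_x$ matrices with the Cauchy density proportional to $\det(1+K_x^2)^{-(N_x+1)/2}$. Equivalently \cite{Br},
\[
 \Sigma_x=(1+iK_x)(1-iK_x)^{-1}
\]
belongs to the circular orthogonal ensemble (COE). Its law is the unique law on symmetric unitary matrices that is invariant under $\Sigma\mapsto U^t\Sigma U$ for unitary $U$.

\begin{thm}\label{HS}
There is $N_0(n)$ such that the following holds if all $N_x\ge N_0(n)$. Let $T$ and $\Gamma>0$ be real symmetric matrices indexed by all colors, and let $H=T+\bigoplus_xK_x$. For every polynomial $P(\Psi)$,
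\begin{multline}\label{HSid}
 \int\prod_xDQ_x\int D\Psi\,P\,e^{-\frac12(\Psi,(sQ+\Gamma-iTs)\Psi)}\\
 =\prod_xc_{N_x}\cdot\E\int D\Psi\,P\,e^{-\frac12(\Psi,(\Gamma-iHs)\Psi)} .
\end{multline}
The constants $c_N$ depend only on $N$ and $n$, and $c_N\to1$ as $N\to\infty$.
\end{thm}

The Sch\"afer--Wegner domain of \cite{SW,MZ} consists of an orbit of $s$ together with flat, massive directions. In \eqref{HSid} only the orbit remains, so no saddle-point approximation is needed.

The second ingredient is probabilistic. A \emph{network of conductance at most} $g\ge2$ is a finite set of channels $a$, with positions $\bar a\in\Z^2$, and a symmetric unitary matrix $S$ such that
\[
 S_{ab}=0\ \text{ if }|\bar a-\bar b|>1,\qquad
 \sum_{a:\,\bar a=z}\ \sum_{b:\,\bar b\neq z}|S_{ab}|^2\le g\quad\text{for all }z .
\]
Let $\zeta_a$ be independent uniform phases. If a set $A$ of channels is left \emph{open} and its complement $Z$ is \emph{closed}, the scattering matrix becomes
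\begin{equation}\label{close}
 S^A=S_{AA}+S_{AZ}\big(\mathrm{Diag}(\zeta_a^{-1})_{a\in Z}-S_{ZZ}\big)^{-1}S_{ZA}.
\end{equation}
Almost surely $S^A$ is well defined, symmetric and unitary. With $\|\cdot\|$ the Hilbert--Schmidt norm, we put for disjoint sets of channels
\[
 \tau(X,Y)=\E\,\big\|S^{X\cup Y}_{YX}\big\|^{1/2}.
\]

\begin{thm}\label{network}
For every network of conductance at most $g$ there is $R\le\exp(g^C)$ such that, if $X$ and $Y$ are the sets of channels at two positions $z\ne z'$,
\[
 \tau(X,Y)\le Cg^{1/4}e^{-|z-z'|/R}.
\]
\end{thm}

\section{Examples}\label{Examples}

\subsection{The square lattice}
Let $\Lambda$ be any finite subset of $\Z^2$, with nearest-neighbor couplings in $[0,\beta_0]$. Then \eqref{couplings} holds with $\bar x=x$ and $\beta=4\beta_0$. Translation invariance is not required.

\subsection{Periodic boundary conditions}
On the torus $(\Z/L\Z)^2$ fix a site $x$, and let the two components of $\bar y$ be the distances from $y$ to $x$ in the two directions. At most four sites share a position, so $\beta=16\beta_0$ will do. Part ii) of theorem \ref{main} then gives decay in the torus distance.

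\subsection{Films and couplings of finite range}
For a film $\Z^2\times\{1,\dots,d\}$, project onto the plane and take $\beta=6d\beta_0$. Thus a film of any thickness is massive. For couplings of range $\rho$, take as the position of a site the $\rho\times\rho$ square that contains it.

\section{Proof}\label{Proof}

In section \ref{sHS} we prove theorem \ref{HS}, and in section \ref{sLimit} we use it to express the sigma model through networks. Theorem \ref{network} is proved in sections \ref{sClosing}--\ref{sDecay}, with the central estimate in section \ref{sLoss}. Section \ref{sEnd} combines the two parts.

\subsection{The Hubbard--Stratonovich transformation}\label{sHS}

Consider first a single site with $N$ colors. Let $\omega=\exp(-\frac12\sum_a(\Psi_a,\Psi_a))$, and let $\mathcal P$ be the space of polynomials times $\omega$. Let $\partial_a$ be the gradient in $\Psi_a$, normalized by $\partial_a\frac12(\Psi_a,\Psi_a)=\Psi_a$. We use the operators
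\[
 \mathcal L_{ab}=(\Psi_a,s\Psi_b)-(\partial_a,s\,\partial_b),\qquad
 \mathcal Y^{\mu\nu}=\sum_a\big(\Psi_{a+}^\mu\partial_{a-}^\nu+\partial_{a+}^\mu\Psi_{a-}^\nu\big),
\]
where $\mu,\nu$ label components in $V_+$ and $V_-$. The $\mathcal Y^{\mu\nu}$ are the vector fields by which $\mathfrak p$ acts on $\Psi$.

\begin{lem}\label{unique}
A linear functional $\ell$ on $\mathcal P$ that vanishes on the ranges of all $\mathcal L_{ab}$ and $\mathcal Y^{\mu\nu}$ is determined by $\ell(\omega)$.
\end{lem}

\subsubsection{Proof of lemma \ref{unique}}
Put $\alpha_a^\dagger=(\Psi_a-\partial_a)/\sqrt2$ and $\alpha_a=(\Psi_a+\partial_a)/\sqrt2$. The map $P\mapsto P(\alpha^\dagger)\omega$ identifies $\mathcal P$ with a polynomial superalgebra, on which the $\alpha_a$ act as derivatives. Since $\STr s=0$,
\[
 \mathcal L_{ab}=(\alpha^\dagger_a,s\alpha_b)+(\alpha_b^\dagger,s\alpha_a),\qquad
 \mathcal Y^{\mu\nu}=\sum_a\big(\alpha_{a+}^\mu\alpha_{a-}^\nu-\alpha_{a+}^{\dagger\mu}\alpha_{a-}^{\dagger\nu}\big).
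\]
Let $GL(N)$ act on the color index of $\alpha^\dagger_+$ by the vector representation, and on that of $\alpha^\dagger_-$ by its dual. The $\mathcal L_{ab}$ represent the symmetric matrices, which generate $\mathfrak{gl}(N)$. By complete reducibility, $\ell$ is determined in each degree by its values on the $GL(N)$-invariants.

By the first fundamental theorem of invariant theory, valid also with odd variables \cite{Ho}, these invariants are generated by the elements $\sum_a\alpha_{a+}^{\dagger\mu}\alpha_{a-}^{\dagger\nu}$. The hypothesis on $\mathcal Y^{\mu\nu}$ gives
\[
 \ell\Big(\sum_a\alpha_{a+}^{\dagger\mu}\alpha_{a-}^{\dagger\nu}\,\varphi\Big)=\ell\Big(\sum_a\alpha_{a+}^{\mu}\alpha_{a-}^{\nu}\,\varphi\Big).
\]
The argument on the right has lower degree, and induction finishes the proof.

\subsubsection{Proof of theorem \ref{HS}}
Let $\Omega_Q=\exp(-\frac12\sum_a(\Psi_a,sQ\Psi_a))$ and $\Omega_K=\exp(\frac i2\sum_{a,b}K_{ab}(\Psi_a,s\Psi_b))$. Define
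\[
 \ell_1(\varphi)=\int DQ\int D\Psi\,\varphi\,\Omega_Q,\qquad
 \ell_2(\varphi)=\E\int D\Psi\,\varphi\,\Omega_K .
\]
We check the hypothesis of lemma \ref{unique} for both functionals, moving the operators from $\varphi$ to $\Omega$ by partial integration.

For $N\ge N_0(n)$ the integral $\ell_1$ converges and permits partial integration in $Q$; see appendix \ref{aConv}. The function $\Omega_Q$ is invariant under the joint action of $\mathfrak g$ on $\Psi$ and $Q$. Invariance of $DQ$ therefore gives $\ell_1\circ\mathcal Y^{\mu\nu}=0$. Moreover,
\[
 (\partial_a,s\,\partial_b)\Omega_Q=\big((\Psi_a,sQ^2\Psi_b)-\delta_{ab}\STr Q\big)\Omega_Q=(\Psi_a,s\Psi_b)\,\Omega_Q ,
\]
so that $\ell_1\circ\mathcal L_{ab}=0$.

In $\ell_2$ the bosonic and fermionic determinants cancel. By Wick's rule the inner integral is a polynomial in the entries of $(1\mp iK)^{-1}=\frac12(1+\Sigma^{\pm1})$. It is thus a smooth function on the compact manifold of symmetric unitary matrices. Clearly $\mathcal Y^{\mu\nu}\Omega_K=0$. For a real symmetric matrix $B$ we have, since $\STr1=0$,
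\[
 \sum_{a,b}B_{ab}\mathcal L_{ab}\,\Omega_K=\sum_{a,b}(B+KBK)_{ab}(\Psi_a,s\Psi_b)\,\Omega_K .
\]
The right side is $-2i$ times the derivative of $\Omega_K$ along the vector field $\dot K=B+KBK$. This field generates the flow $\Sigma\mapsto e^{itB}\Sigma e^{itB}$, which preserves the COE. Hence $\ell_2\circ\mathcal L_{ab}=0$.

As $\ell_2(\omega)=1$, lemma \ref{unique} yields $\ell_1=c_N\ell_2$ with $c_N=\ell_1(\omega)$. Appendix \ref{aConv} shows that $c_N\to1$.

Taking the product over the sites, we obtain \eqref{HSid} for $\Gamma=1$, $T=0$ and all $P$. Both sides of \eqref{HSid} are real analytic in $(\Gamma,T)$ on the connected set $\Gamma>0$. For the left side this follows from appendix \ref{aConv}. For the right side it follows from Wick's rule and the locally uniform boundedness of $(\Gamma\mp iH)^{-1}$. Derivatives in $(\Gamma,T)$ merely change $P$, so the Taylor series at $(1,0)$ agree. This proves the theorem.

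\subsection{The sigma model as a limit of networks}\label{sLimit}

Let $k$ be large. Give the site $x$ a group of $k$ colors for each $y$ with $\beta_{xy}>0$, and one further group of $k$ \emph{probe} colors. For each such pair $\{x,y\}$, let $T$ couple the two corresponding groups by $\sqrt{\beta_{xy}/k}$ times the unit matrix. Let $\Gamma$ equal $\gamma=h/k$ on the probe colors and zero on the others. Define $\cT$ as the restriction of $2\gamma(\Gamma-iH)^{-1}$ to the probe colors, and let $\cT_{xy}$ be its $k\times k$ blocks.

\begin{lem}\label{limit}
\begin{enumerate}
\item To each polynomial $F$ in $(Q_x)_{x\in X}$ there corresponds a polynomial $\widehat F$, independent of $k$, in traces of cyclic products of the blocks $\cT_{xy}$ and $\overline{\cT_{xy}}$, $x,y\in X$, such that
\[
 \langle F\rangle=\lim_{k\to\infty}\E\,\widehat F(\cT).
\]
For disjoint $X,X'$ one has $\widehat{FF'}=\widehat F\,\widehat{F'}$ on symmetric matrices whose blocks between $X$ and $X'$ vanish. Also $\widehat1=1$, and
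\begin{equation}\label{twopoint}
 \langle q_xq_y\rangle=\lim_{k\to\infty}(2h)^{-2}\,\E\|\cT_{xy}\|^2 .
\end{equation}
\item There is a network of conductance at most $g=4\beta+2$, random but independent of the phases, with a set $O$ of channels such that $\cT=1+S^O$ in law.
\end{enumerate}
\end{lem}

\subsubsection{Proof of $i)$}
Let $\mathcal O_x=k^{-1}\sum_a\Psi_a(\Psi_a,\cdot)\in\mathrm{End}(V)$, the sum running over the probe colors of $x$. Let $P$ be obtained from $F$ by substituting $\mathcal O_xs$ for $Q_x$. Apply \eqref{HSid} with $\Gamma$ equal to $\epsilon$ on the non-probe colors, and let $\epsilon\to0$.

On the right side the covariances of $\Psi_+$ and $\Psi_-$ on the probe colors become $k\cT/2h$ and its complex conjugate. The limit may be taken under $\E$, since these covariances are bounded by $1/\gamma$ and $H$ is almost surely invertible. Wick's rule defines $\widehat F$ and gives the factorization property. For $F=q_xq_y$ there is a single pairing, and it gives $(2h)^{-2}\|\cT_{xy}\|^2$.

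On the left side the Gaussian integral factorizes over the groups of colors. It produces the weight
\begin{equation}\label{kweight}
 \prod_{\{x,y\}}\SDet^{-k/2}\Big(1+\frac{\beta_{xy}}kQ_xQ_y\Big)\prod_x\SDet^{-k/2}\Big(1+\frac hk\,sQ_x\Big),
\end{equation}
multiplied by the Gaussian average of $P$. The probe colors of $x$ are independent with covariance $(sQ_x+\gamma)^{-1}=Q_xs+O(1/k)$, so this average is $F(Q)+O(1/k)$. As $k\to\infty$, \eqref{kweight} tends to \eqref{weight}. Both limits commute with the $Q$ integral by appendix \ref{aConv}.

\subsubsection{Proof of $ii)$}
Take an \emph{inner} channel for each color and an \emph{outer} channel for each probe color. Let $I_x$ and $O_x$ be the sets of inner and outer channels of $x$, all placed at $\bar x$, and let $O=\bigcup_xO_x$. Let $S^0$ be the direct sum of the matrices
\[
 \frac1{1+t^2}\begin{pmatrix}1-t^2&2it\\2it&1-t^2\end{pmatrix},\qquad
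 \frac1{1+\gamma}\begin{pmatrix}1-\gamma&2\sqrt\gamma\\2\sqrt\gamma&\gamma-1\end{pmatrix}.
\]
The first acts on each pair of colors coupled by $T$, with $t^2=\beta_{xy}/k$. The second acts on each probe color and its outer channel. The inner block of $S^0$ is $2(1+\Gamma-iT)^{-1}-1$. With $\Sigma=\bigoplus_x\Sigma_x$ we have $\Sigma^{-1}+1=2(1+i\bigoplus_xK_x)^{-1}$, and the resolvent identity gives
\[
 \cT-1=S^0_{OO}+S^0_{O,\mathrm{in}}\big(\Sigma^{-1}-S^0_{\mathrm{in},\mathrm{in}}\big)^{-1}S^0_{\mathrm{in},O}.
\]
Write $\Sigma_x=U_x^t\,\mathrm{Diag}(\zeta_a)\,U_x$ with independent Haar unitaries $U_x$. Let $U=\bigoplus_xU_x$, extended by the identity on $O$. Then $\cT-1=S^O$ for $S=US^0U^t$. The rotation preserves the norms of the blocks between sites, and
\begin{equation}\label{bare}
 \|S_{I_xI_y}\|^2\le4\beta_{xy}\quad(x\ne y),\qquad \|S_{I_xO_x}\|^2\le4h .
\end{equation}
This proves the lemma. Note that $O_x$ is coupled to $I_x$ only.

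\subsection{Closing channels}\label{sClosing}

Formula \eqref{close} is a Schur complement, so channels can be closed one at a time and in any order. The next channel may be chosen as a function of the phases already used. Its own phase is then still uniform, and the result depends only on the final set $A$. Closing a set $Z$ changes only the entries between channels coupled to $Z$. If $Z$ consists of two parts not coupled to each other, their contributions to \eqref{close} add.

Let $S$ now denote the current matrix on the open channels. Put $w_a=1-|S_{aa}|^2=\sum_{b\ne a}|S_{ab}|^2$. For a real function $f$ on the channels, viewed as a diagonal matrix, define
\[
 \Theta=fS-Sf,\qquad J=S^*\Theta=S^*fS-f,
\]
and
\begin{gather*}
 e_a=\sum_b|S_{ab}|^2(f_b-f_a)^2,\qquad v_a=J_{aa}=\sum_b|S_{ab}|^2(f_b-f_a),\\
 \kappa_a=(\Theta^t\bar S\Theta)_{aa},\qquad \cE(f)=\frac12\sum_ae_a .
\end{gather*}
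The matrix $J$ is hermitian. The $a$-th columns of $\Theta$ and $J$ have squared norm $e_a$, and $|\kappa_a|\le e_a$. We write $\cE(f,f')$ and $e_a(f,f')$ for the associated bilinear forms. For a pair of functions, $e_a$ and $\cE$ are summed over the two components.

Close one channel $p$, and abbreviate $r=S_{pp}$, $w=w_p$. If $w=0$ the other entries do not change, and all quotients by $w$ below are read as zero. Otherwise
\begin{equation}\label{one}
 S'_{ab}=S_{ab}+\lambda S_{ap}S_{pb},\qquad
 \lambda=\frac{\zeta_p}{1-\zeta_pr}=\frac{\bar r+u}w,\qquad u=\frac{\zeta_p-\bar r}{1-\zeta_pr}.
\end{equation}
Here $\E\lambda=\E\lambda^2=0$ and $\E|\lambda|^2=1/w$. The variable $u$ lies on the unit circle, with density $w/|u+\bar r|^2\ge w/4$ relative to the uniform law. Primes refer to the state after closing $p$.

\begin{lem}\label{closing}
\begin{enumerate}
\item The entries of $S$ are martingales, and
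\[
 \E|S'_{ab}|^2=|S_{ab}|^2+|S_{ap}|^2|S_{pb}|^2/w .
\]
Every positive power of a seminorm of a block that stays open is a submartingale.
\item One has
\begin{equation}\label{energy}
 \cE'(f)=\cE(f)-2\re(\lambda\kappa_p)-|\lambda|^2v_p^2 .
\end{equation}
Hence $\E\,\cE'(f)=\cE(f)-v_p^2/w$.
\item $\cE'(f)$ and $\kappa'_a$ are trigonometric polynomials in $u$ of degree at most two. The coefficient of $u$ in $\cE'(f)$ and the coefficient of $u^{-1}$ in $\kappa'_a$ are
\[
 -\frac1w\Big(\kappa_p+\frac{rv_p^2}w\Big)\qquad\text{and}\qquad
 \frac1w\Big(J_{pa}+\frac{\bar r\,v_pS_{pa}}w\Big)^2 .
\]
\item Let $f$ be a pair of functions and $\delta>0$. Let $I$ be the set of those channels of a given set that are still open, and $M=\sum_{a\in I}w_a$. Call $p\in I$ admissible if $e_p\le w_p\min(\delta,2\cE/M)$. Suppose that only admissible channels are closed, up to a stopping time. With $\cE_0$ and $\cE_1$ the initial and final energies,
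\[
 \E\sum_{p\ \mathrm{closed}}\frac{e_p^2}{w_p}\le4\delta\cE_0,\qquad
 \E\,\cE_1^2\le\cE_0^2+8\delta\cE_0 .
\]
An admissible channel exists if $\delta M>2\cE$. One also exists if $I\neq\emptyset$ and $\delta\ge\max|f_a-f_b|^2$.
\end{enumerate}
\end{lem}

In sums over closed channels, each term is evaluated just before that channel is closed.

\subsubsection{Proof of $i)$--$iii)$}
Part i) follows from \eqref{one}, because $S'$ is holomorphic in $\zeta_p$ on the closed unit disc.

For ii) we may assume $f_p=0$. Symmetry and unitarity give $\sum_{b\ne p}\bar S_{ab}S_{bp}=-\bar S_{ap}r$ for $a\ne p$. Therefore
\[
 \sum_{a,b\ne p}\bar S_{ab}S_{ap}S_{pb}(f_a-f_b)^2=-2re_p-2\kappa_p .
\]
Expanding $|S'_{ab}|^2$ we get
\[
 \cE'=\cE-e_p-2\re\big(\lambda(re_p+\kappa_p)\big)+|\lambda|^2(we_p-v_p^2).
\]
Since $w|\lambda|^2=1+2\re(r\lambda)$, the terms with $e_p$ cancel. This proves \eqref{energy}, and the same relation gives the first coefficient in iii).

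Finally, $\Theta'$ is affine in $u$, while $\bar S'$ is affine in $u^{-1}$. The coefficient of $u^{-1}$ in $\kappa_a'$ is thus $1/w$ times the square of
\[
 \sum_{b\ne p}\bar S_{bp}\Theta'_{ba}\Big|_{u=0}
 =J_{pa}-\bar r\,\Theta_{pa}+\frac{\bar r}wS_{pa}\big(v_p+w(f_p-f_a)\big).
\]
As $\Theta_{pa}=(f_p-f_a)S_{pa}$, this is the stated expression.

\subsubsection{Proof of $iv)$}
Let $\Phi=\max_{0\le\rho\le\delta}(4\rho\,\cE-\rho^2M)$. The maximum is attained at $\rho=\min(\delta,2\cE/M)$, and $0\le\Phi\le4\delta\cE$. By i), $\E M'\le M-w_p$. Using the same $\rho$ after the step, we find
\[
 \E\Phi'\ge\Phi-4\delta(\cE-\E\,\cE')+\rho^2w_p .
\]
So the non-negative quantity $4\delta\cE-\Phi$ decreases in the mean by at least $\rho^2w_p\ge e_p^2/w_p$. This is the first bound.

By \eqref{energy}, $0\le\cE_1\le\cE_0-2\sum\re(\lambda\kappa_p)$. The last term is a martingale with variance at most $2\E\sum e_p^2/w_p$, which gives the second bound. The existence statements follow from $\sum_{a\in I}e_a\le2\cE$ and $e_p\le w_p\max|f_a-f_b|^2$.

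\subsection{Loss of conductance at every scale}\label{sLoss}

A \emph{block} $B$ of side $R$ is the set of channels in an $R\times R$ square of positions. Its interior $B^\circ$ consists of the channels that are not in the outermost layer of that square. Let $\cE_B(f)=\frac12\sum_{a\in B}e_a$, evaluated after closing exactly $B^\circ$. Define the conductance at scale $R$ by
\[
 \sigma_R=\sup\E\,\cE_B(f),
\]
the supremum being over blocks of side $R$ and $1/R$-Lipschitz functions $f$ of the position. Closing channels in $B^\circ$ does not affect the rows outside $B$. Hence $\sigma_R\le g/2$ by lemma \ref{closing} ii).

Let $\sigma_*>0$ be the absolute constant which will be fixed in section \ref{sDecay}. From here on $c$ and $C$ may depend on it.

\begin{lem}\label{loss}
If $\sigma_R\ge\sigma_*$, then $\sigma_{16R}\le\sigma_R-g^{-C}$.
\end{lem}

The idea is as follows. By \eqref{energy}, energy is lost whenever the function $f$ can be improved, and a large fluctuation of the energy makes this possible. We first reach a state in which the channels to be closed have bounded total weight $M$ but still carry much of $J$. In such a state, two suitably chosen closings produce a large fluctuation with probability bounded from below.

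\subsubsection{Setting}
Write $\sigma=\sigma_R$. Let $B$ be a block of side $16R$, divided into $256$ cells $B_i$ of side $R$. Let $f$ be $1/R$-Lipschitz, and subtract a constant so that $|f|\le16$ on $B$. Note that $256\sigma_{16R}$ is the supremum of $\E\,\cE_B(f)$ over such $B$ and $f$.

The \emph{initial state} is obtained by closing all $B_i^\circ$. For this and any later state, let $\Delta$ be $\cE(f)$ minus the conditional mean of $\cE(f)$ after all of $B^\circ$ has been closed. It is a non-negative supermartingale, and it decreases in the mean by $v_p^2/w_p$ when $p$ is closed. If $\Delta_0$ is its initial value, then
\[
 \E\,\cE_B(f)=\sum_i\E\,\cE_{B_i}(f)-\E\Delta_0\le256\sigma-\E\Delta_0 .
\]
It therefore suffices to prove $\E\Delta_0\ge g^{-C}$ under the assumptions
\begin{equation}\label{assume}
 \sum_i\E\,\cE_{B_i}(f)\ge255\sigma,\qquad\E\Delta_0\le\sigma ,
\end{equation}
since otherwise $\E\,\cE_B(f)\le255\sigma$.

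Let $B'$ and $B''$ consist of the central $14\times14$ and $12\times12$ cells. Measuring distances to the corresponding squares, put
\[
 \tilde f=f\cdot\big(1-\dist(\cdot,B')/R\big)_+,\qquad
 \chi=2\big(1-\dist(\cdot,B'')/R\big)_+-1 .
\]
Thus $\tilde f=f$ on $B'$ and $\tilde f=0$ outside $B^\circ$. Similarly $\chi=1$ on $B''$ and $\chi=-1$ outside $B'^\circ$. Both functions are bounded by $16$ and are $C/R$-Lipschitz. Before any channel is closed, $\widehat\cE:=\cE(\tilde f)+\cE(\chi)$ is at most $Cg$.

Starting from the initial state we shall only close channels in $B'^\circ$. Let $I$ be the set of those that are still open, and $M=\sum_{a\in I}w_a$. These closings change only the entries within $B'\times B'$, and the columns of $S$ indexed by $I$ are supported in $B'$. Consequently the corresponding columns of $\Theta$ and $J$ are the same for $f$ and $\tilde f$, and $\cE(f,\tilde f)-\cE(f)$ stays constant.

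If $\varphi$ is supported on the open channels of $B^\circ$, then $f$ and $f+t\varphi$ have the same final energy. Hence $\cE(f)-\Delta\le\cE(f+t\varphi)$ for all real $t$, and so
\begin{equation}\label{dirichlet}
 \Delta\ge\frac{\cE(f,\varphi)^2}{\cE(\varphi)},\qquad\text{in particular}\qquad
 \Delta\ge\frac D2,\quad D:=\sum_{a\in I}\frac{v_a^2}{w_a}.
\end{equation}
For the second inequality take $\varphi_a=v_a/w_a$ on $I$ and zero elsewhere; then $\cE(f,\varphi)=-D$ and $\cE(\varphi)\le2D$. We shall follow the quantities
\[
 \mathcal N=M+\cE(\tilde f),\qquad F_0=|\cE(f,\tilde f)|,\qquad
 F_1=\sum_{a\in I}|\kappa_a|,\qquad F_2=\|J_{II}\|^2 .
\]

\subsubsection{Step I: Reaching a state of bounded weight}
We claim that, with probability at least $cg^{-2}$, a state is reached in which
\begin{equation}\label{goal}
 \mathcal N\le Cg^4,\qquad F_2\ge\sigma_* .
\end{equation}

Apply lemma \ref{closing} iv) to the pair $(\tilde f,\chi)$, whose local energies we denote by $\hat e_a$. Taking $\delta$ to be a large constant, we may close all of $\bigcup_iB_i^\circ$ in an admissible order. This shows that $\E\,\widehat\cE^{\,2}\le Cg^2$ in the initial state. Next take $\delta=c_1g^{-2}$, with $c_1$ small, and close admissible channels of $I$ until $\delta M\le2\widehat\cE$. For this second stage,
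\begin{equation}\label{stage}
 \E\sum\frac{\hat e_p^2}{w_p}\le\frac{Cc_1}g,\qquad
 \E\sum\frac{v_p(\chi)^2}{w_p}\le Cg,\qquad
 \E\sum\frac{v_p(f)^2}{w_p}\le\sigma ,
\end{equation}
and at its end we still have $\E\,\widehat\cE^{\,2}\le Cg^2$.

To see that the energy has not moved to the boundary, consider
\[
 \mathcal X=\sum_{a\in B}\chi_ae_a(f).
\]
The columns of $J$ indexed by $I$ are supported in $B$, and $J$ is hermitian. Therefore
\begin{equation}\label{XF}
 \mathcal X\le\sum_{a\in I}e_a(f)-\sum_{b\in B\setminus I}e_b(f)\le F_2\le2\widehat\cE .
\end{equation}
There are $112$ cells outside $B''$. By \eqref{assume}, in the initial state
\[
 \E\mathcal X\ge2\cdot255\,\sigma-4\cdot112\,\sigma=62\sigma .
\]
Lemma \ref{closing} i) gives the conditional mean change when $p$ is closed:
\[
 \E\mathcal X'-\mathcal X=\frac{v_p(\chi)e_p(f)-2v_p(f)e_p(f,\chi)-2\chi_pv_p(f)^2}{w_p}.
\]
Both $e_p(f)$ and $2|e_p(f,\chi)|$ are at most $\hat e_p$. By \eqref{stage} and the Cauchy--Schwarz inequality, the total mean change is at most $2\sigma+C\sqrt{c_1}$ in modulus. For $c_1$ small we thus have $\E\mathcal X\ge3\sigma$ at the end of the stage.

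Let $\pi$ be the probability that $\mathcal X\ge\sigma$ and $\widehat\cE\le t$ at that time. By \eqref{XF},
\[
 3\sigma\le\sigma+2t\pi+2\,\E\,\widehat\cE^{\,2}/t .
\]
Choose $t=Cg^2$ so that the last term is at most $\sigma$. Then $\pi\ge cg^{-2}$. On this event $M\le2t/\delta$ and $F_2\ge\sigma$, which proves \eqref{goal}.

\subsubsection{Step II: Producing a loss}
We prove the following for $j=0,1,2$, with absolute constants $C_j$. For every $L\ge2$ and every state of the kind considered,
\begin{equation}\label{chain}
 \mathcal N\le L\ \text{ and }\ F_j\ge1/L\qquad\Longrightarrow\qquad\Delta\ge L^{-C_j}.
\end{equation}
For $j=0$ this is \eqref{dirichlet} with $\varphi=\tilde f$. Let $j\in\{1,2\}$, and assume \eqref{chain} for $j-1$. Let $S^{(0)}$ be a state that satisfies the hypothesis for $j$.

To compare matrices before and after further closings, keep each newly closed channel $p$ as a decoupled index. Its diagonal entry is set to a point of the unit circle nearest to $r$. The matrix remains symmetric and unitary, and the index $p$ contributes nothing to $\mathcal N$ or $F_j$.

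Now $\sqrt{\mathcal N}$ is a seminorm of $S$, bounded by $C\|S\|$. The matrices $\Theta$ and $J$ formed with $\tilde f$ are $C$-Lipschitz functions of the unitary matrix $S$, and they have norm at most $\sqrt{2\mathcal N}$. Also $\kappa_a=\sum_b\Theta_{ba}J_{ba}$. It follows that
\begin{equation}\label{ball}
 \|S-S^{(0)}\|\le\varrho:=cL^{-3/2}\qquad\Longrightarrow\qquad\mathcal N\le2L,\quad F_j\ge\frac1{2L}.
\end{equation}

Call a state \emph{successful} if $D\ge1/(12L)$, or if $\mathcal N\le CL$ and $F_{j-1}\ge1/(32L^2)$. By \eqref{dirichlet} and the induction hypothesis, $\Delta\ge L^{-C}$ in a successful state.

Consider an unsuccessful state in the ball \eqref{ball}. After closing $p\in I$, the quantity $F_{j-1}'$ is the norm of a trigonometric polynomial in $u$ of degree at most two. For $j=1$ this polynomial is $\cE'(f,\tilde f)$. For $j=2$ it is the vector $(\kappa'_a)_{a\in I\setminus p}$ with the $\ell^1$ norm. Let $\theta_p$ be the norm of the coefficient given in lemma \ref{closing} iii). In the two cases,
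\[
 w_p\theta_p\ge|\kappa_p|-\frac{v_p^2}{w_p},\qquad\qquad
 w_p\theta_p\ge\frac12\sum_{a\in I}|J_{pa}|^2-\frac32\,\frac{v_p^2}{w_p}.
\]
For the second we used $|z+z'|^2\ge\frac12|z|^2-|z'|^2$ and $J_{pp}^2\le v_p^2/w_p$. In either case
\[
 \sum_{p\in I}w_p\theta_p\ge\frac12F_j-\frac32D\ge\frac1{8L}.
\]
Since $M\le2L$, there is $p$ with $w_p>0$ and $\theta_p\ge1/(16L^2)$. Close this channel.

The supremum norm of a trigonometric polynomial dominates each of its coefficients. As the degree is at most two, the derivative is bounded by six times the supremum. Hence $F'_{j-1}\ge\theta_p/2$ on an arc of length at least $1/6$. One closing changes $S$ by at most $C$ in norm, so that $\mathcal N'\le CL$. Since $u$ has density at least $w_p/4$, the new state is successful with probability at least $cw_p$.

Repeat this until the state is successful or has left the ball. One of the two must happen, because $F_j=0$ when $I$ is empty. If $\pi$ is the probability of ending in a successful state, then
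\[
 \pi\ge c\,\E\sum_{p\ \mathrm{closed}}w_p .
\]
Each increment of $S$ has two parts. The first is the martingale difference $\lambda S_{ap}S_{pb}$, whose mean squared norm is $w_p$. The second is the change of row and column $p$, whose squared norm is at most $3w_p$. The second parts have disjoint supports for different $p$. Therefore the final matrix obeys
\[
 \E\|S-S^{(0)}\|^2\le8\,\E\sum w_p\le C\pi .
\]
By Markov's inequality $1-\pi\le C\pi/\varrho^2$, so $\pi\ge cL^{-3}$. As $\Delta$ is a supermartingale, its value at $S^{(0)}$ is at least $\pi L^{-C}$. This proves \eqref{chain}.

Combining \eqref{goal} with \eqref{chain} for $j=2$ and $L=Cg^4$ gives $\E\Delta_0\ge g^{-C}$. Lemma \ref{loss} is proved.

\subsection{Exponential decay in networks}\label{sDecay}

We now turn a small conductance at one scale into exponential decay.

\begin{lem}\label{tau}
\begin{enumerate}
\item If $A\supset X\cup Y$, then $\E\|S^A_{YX}\|^{1/2}\le\tau(X,Y)$.
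\item $\tau(X,Y)$ is symmetric, and it is increasing and subadditive in $X$. If $Y$ is the set of channels at one position, then $\tau(X,Y)\le g^{1/4}$.
\item Let $X,W,Y$ be disjoint with union $A$, and suppose that $S^A_{YX}=0$. Then
\[
 \tau(X,Y)\le C\,\E\big(\|S^A_{YW}\|^{1/2}\|S^A_{WX}\|^{1/2}\big).
\]
\end{enumerate}
\end{lem}

\subsubsection{Proof of lemma \ref{tau}}
Part i) is lemma \ref{closing} i), and it implies subadditivity. When $X\cup Y$ is open, $\|S_{YX}\|^2=\cE(1_Y)$. The fourth root of this energy is a supermartingale. This gives monotonicity, and also the bound $g^{1/4}$, since $\cE(1_Y)\le g$ before any channel is closed. For iii), close $W$ by \eqref{close}. Multiply all its phases by a common uniform phase, which does not change their law, and apply \eqref{weak} from appendix \ref{aWeak}.

\subsubsection{Proof of theorem \ref{network}}
By lemma \ref{loss} and $\sigma_1\le g/2$, there is $R=16^j\le\exp(g^C)$ with $\sigma_R<\sigma_*$. Tile the plane by cells of side $R$. Let $Y$ be the set of channels at $z'$, and let $X$ be a cell at cell distance $d\ge3$ from the cell of $z'$.

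Let $W$ be the layer of channels at distance $R+1$ from the square of $X$, and put $A=X\cup W\cup Y$. The layer separates $X$ from $Y$, so $S^A_{YX}=0$. The block $S^A_{WX}$ depends only on the phases inside the layer, and $S^A_{YW}$ only on those outside. These two blocks are thus independent.

The layer is covered by the $16$ cells $X_i$ at cell distance two from $X$. By lemma \ref{tau},
\[
 \E\|S^A_{YW}\|^{1/2}\le\sum_{i=1}^{16}\tau(X_i,Y).
\]
For the other factor take $f=(1-\dist(\cdot,X)/R)_+$. When $A$ is open, $\|S^A_{WX}\|^2=\cE(f)$. The mean of this energy is at most its mean in the state where only the interiors of the eight cells $B_i$ adjacent to $X$ are closed. In that state every pair contributing to $\cE(f)$ has a member in some $B_i$. Hence
\[
 \E\|S^A_{WX}\|^2\le2\sum_{i=1}^8\E\,\cE_{B_i}(f)\le16\sigma_R .
\]
Lemma \ref{tau} iii) now yields
\[
 \tau(X,Y)\le C\sigma_R^{1/4}\max_i\tau(X_i,Y),
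\]
with a constant $C$ that does not involve $\sigma_*$. We fix $\sigma_*$ by $C\sigma_*^{1/4}=e^{-2}$. Iteration gives $\tau(X,Y)\le g^{1/4}e^{2-d}$. The theorem follows by monotonicity in $X$, since $d\ge|z-z'|/R-1$ for the cell containing $z$. For $d\le2$ it is contained in lemma \ref{tau} ii).

\subsection{Correlations of the sigma model}\label{sEnd}

We use the network of lemma \ref{limit} and apply the preceding results conditionally on $U$. Phases for the outer channels are added as auxiliary variables. Since theorem \ref{network} remains true when $R$ is increased, we take $R=\exp(g^C)$ with $g=4\beta+2$. We shall prove theorem \ref{main} with $m=1/(8R)$.

\subsubsection{Proof of $i)$}
Normalization and positivity follow from lemma \ref{limit}. Since $\cT-1$ is unitary,
\begin{equation}\label{ward}
 \sum_y\|\cT_{xy}\|^2=2\re\Tr\cT_{xx}.
\end{equation}
The martingale property gives $\E\,\cT=1+S_{OO}=2\gamma/(1+\gamma)$. So the mean of \eqref{ward} tends to $4h$, and \eqref{twopoint} gives the sum rule.

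\subsubsection{Proof of $ii)$}
By i) we may assume $\bar x\ne\bar y$. Closing all outer channels except $O_x\cup O_y$ can only increase $\E\|\cT_{yx}\|^2$. In the resulting state this squared norm equals both $\cE(1_{O_x})$ and $\cE(1_{O_y})$.

Consider the earlier state in which $I_x$ is still open, and put $X=I_x\cup O_x$. There $\cE(1_{O_x})\le4h$ by \eqref{bare}, while $\cE(1_{O_y})=\|S^{X\cup O_y}_{O_yX}\|^2$. Both energies are supermartingales. Therefore
\[
 \E\|\cT_{yx}\|^2\le\E\min\big(4h,\|S^{X\cup O_y}_{O_yX}\|^2\big)\le(4h)^{3/4}\,\tau(X,O_y).
\]
Lemma \ref{tau} iii) with $W=I_y$, together with \eqref{bare}, gives
\[
 \tau(X,O_y)\le C(4h)^{1/4}\,\tau(X,I_y\cup O_y).
\]
By monotonicity and theorem \ref{network}, $\E\|\cT_{yx}\|^2\le Chg^{1/4}e^{-|\bar x-\bar y|/R}$. This bound is uniform in $k$, and \eqref{twopoint} completes the proof.

\subsubsection{Proof of $iii)$}
Here $C'$ denotes constants with the dependence allowed in the theorem.

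We first bound the moments of $\Tr\cT_{xx}$. By lemma \ref{closing} i), its absolute moments only increase if all channels except $O_x$ are closed. In that state the rest of the system presents a symmetric unitary $k\times k$ matrix to the probe colors of $x$. This matrix inherits the invariance of $\Sigma_x$, so it is COE distributed. Thus $\cT_{xx}$ has the same law as for an isolated site.

For an isolated site, use lemma \ref{limit} with $n\ge j$ and a product of $j$ distinct even diagonal entries of $Q$ from each of $V_+$ and $V_-$. It shows that $\E|\Tr\cT_{xx}|^{2j}$ converges as $k\to\infty$. Hence all these moments are bounded for large $k$, uniformly in $\Lambda$ and the couplings. By \eqref{ward} the same is true of $\|\cT_{xy}\|$, and so of every trace that occurs in $\widehat F$. This settles the case where $\rho=\dist(\bar X,\bar X')$ is less than two.

Let $\rho\ge2$, and let $W$ be the set of inner channels at distance $\lfloor\rho/2\rfloor$ from $\bar X$. It occupies at most $C'\rho$ positions. Put $\cT^\circ=1+S^{O\cup W}_{OO}$. The blocks of $\cT^\circ$ between $X$ and $X'$ vanish, and its restrictions to $X$ and to $X'$ are independent. Consequently
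\begin{equation}\label{factor}
 \E\,\widehat{FF'}(\cT^\circ)=\E\,\widehat F(\cT^\circ)\;\E\,\widehat{F'}(\cT^\circ).
\end{equation}
The moment bounds also hold for $\cT^\circ$, for which \eqref{ward} becomes an inequality.

Let $Y=\bigcup_{x\in X\cup X'}O_x$ and
\[
 \delta=\|(\cT-\cT^\circ)_{YY}\|+\sum_{x\in X\cup X'}|\Tr(\cT-\cT^\circ)_{xx}| .
\]
We pass from $\cT^\circ$ to $\cT$ by closing $W$. By \eqref{weak}, the conditional mean of $\delta^{1/2}$ is at most $C'\|S^{O\cup W}_{WY}\|$. Jensen's inequality, lemma \ref{tau} and theorem \ref{network} then give
\[
 \E\,\delta^{1/4}\le C'\,\tau(Y,W)\le C'\rho\,e^{-\rho/(2R)} .
\]
Let $\nu=1+\sum_{x\in X\cup X'}(|\Tr\cT_{xx}|+|\Tr\cT^\circ_{xx}|)$, so that $\delta\le C'\nu$. Replacing $\cT^\circ$ by $\cT$ changes each polynomial in \eqref{factor} by at most $C'\nu^j\delta\le C'\nu^{j+1}\delta^{1/8}$, where $j$ depends only on the degrees. By the Cauchy--Schwarz inequality the mean change is at most $C'\sqrt\rho\,e^{-\rho/(4R)}$. Letting $k\to\infty$ proves iii), and with it theorem \ref{main}.

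\begin{rem}
Orthogonal symmetry enters through the last term of \eqref{energy}. Without the symmetry of $S$, the square $v_p^2$ is replaced by the product of an incoming and an outgoing drift, which has no sign. The argument therefore says nothing about the unitary and symplectic models. The dimension enters through the fact that $\sigma_R$ needs no rescaling when $256$ cells are joined.
\end{rem}

\appendix
\section{Convergence of the $Q$ integrals}\label{aConv}

Let $Q_0=g_0sg_0^{-1}$ be the numerical part of $Q$. The boson-boson block of $sQ_0$ is positive definite with determinant one; call its largest eigenvalue $|Q|$. The fermion-fermion block is unitary. The Haar measure of $\{|Q|\le t\}$ grows polynomially in $t$. The coefficients of $Q$ in the $\xi$ expansion are polynomially bounded in $|Q|$, and so are those of the vector fields representing $\mathfrak g$. In this appendix, constants may depend on all parameters except those stated. An expansion in the $\xi$ variables produces a number of factors that is bounded independently of the number of colors.

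\emph{Decay.} Pair $\prod_x\Omega_{Q_x}$ with a Schwartz function of $\Psi$. For each color of $x$, the Gaussian integral along the top eigenvector contributes a factor $|Q_x|^{-1/2}$. Each $\xi$ coefficient of the result, and of its first derivatives in $Q$, is therefore bounded by a Schwartz seminorm times $\prod_x|Q_x|^{b-N_x/2}$, where $b$ depends only on $n$. For large $N_x$ this gives absolute convergence. It gives analyticity in $(\Gamma,T)$ as well, since the test function in \eqref{HSid} depends analytically on these parameters. It also makes the boundary terms in partial integration vanish, as is seen by cutting off smoothly at $|Q|=t$ and letting $t\to\infty$.

\emph{The constant.} We have $c_N=\int DQ\,\SDet^{-N/2}(1+sQ)$, the integrand being defined globally by its Gaussian integral. The numerical part of the integrand has modulus less than one except at $Q_0=s$. So the contribution from outside any neighborhood of $s$ is exponentially small in $N$. For $Q=e^Xse^{-X}$ near $s$ the integrand is
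\[
 \SDet^{-N/2}\cosh X=\exp\big(-\tfrac N4\STr X^2+N\,O(X^4)\big).
\]
Rescale $X$ by $2/\sqrt N$. This has Berezinian one, because the even and odd dimensions of $\mathfrak p$ agree. Laplace's method and our normalization of $DQ$ give $c_N\to1$.

\emph{The limits in lemma \ref{limit}.} Fix a large $k$. The integral over the non-probe colors is polynomially bounded in the $|Q_x|$, uniformly as $\epsilon\to0$, with a degree independent of $k$. Indeed, its bosonic Gaussian is dominated by the one with matrix $sQ_0$. The probe colors supply the factor $\prod_x|Q_x|^{-k/2}$. This justifies the limit $\epsilon\to0$.

Next consider a factor $\SDet^{-k/2}(1+tA/k)$ of \eqref{kweight}, where $A$ is $Q_xQ_y$ or $sQ_x$. The numerical part of $A$ has a unitary fermion-fermion block, and a boson-boson block $A_B$ with positive eigenvalues. Expand $k\STr\log(1+tA/k)$ about this numerical part. Each $\xi$ coefficient of the factor is then bounded, uniformly for large $k$, by a polynomial in the $|Q_x|$ times $\det^{-k/2}(1+tA_B/k)$. This determinant factor is at most one. For $A=sQ_x$ and $k\ge k_0$ it is at most $(1+h|Q_x|/k_0)^{-k_0/2}$. The Gaussian average of $P$ is polynomially bounded too, uniformly in $k$. With $k_0$ large, dominated convergence justifies the limit $k\to\infty$.

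\section{A fractional moment bound}\label{aWeak}

Let $\Xi$ be a contraction and $\zeta$ a uniform phase. For matrices $P,P'$ of compatible sizes put $G(\zeta)=P(1-\zeta\Xi)^{-1}P'$. Then
\begin{equation}\label{weak}
 \E\|G\|^{1/2}\le C\|P\|^{1/2}\|P'\|^{1/2},\qquad
 \E|\Tr G|^{1/2}\le C\|P\|^{1/2}\|P'\|^{1/2},
\end{equation}
the second bound applying when $G$ is square. The constants do not depend on the dimensions. This is the circular form of the estimate in \cite{AENSS}; see also \cite{O2}. We include the short proof.

For a unit vector $a$, the function $\phi(\zeta)=a^*(1-\zeta\Xi)^{-1}a$ has positive real part in the unit disc, and $\phi(0)=1$. Thus $|\phi|^{1/2}\le\sqrt2\,\re\phi^{1/2}$. The mean value property and Fatou's lemma give $\E|\phi|^{1/2}\le\sqrt2$. By polarization and scaling,
\[
 \E|a^*(1-\zeta\Xi)^{-1}b|^{1/2}\le C|a|^{1/2}|b|^{1/2}
\]
for all vectors $a,b$. Applied to $\Xi\otimes1$, this is the bound on the trace. For the other bound take $a=P^*\eta$ and $b=P'\eta'$, where $\eta,\eta'$ are independent standard complex Gaussian vectors. The Gaussian mean of $|a|^{1/2}|b|^{1/2}$ is at most $\|P\|^{1/2}\|P'\|^{1/2}$. The Gaussian mean of $|\eta^*G\eta'|^{1/2}$ is at least $c\|G\|^{1/2}$, by the equivalence of moments of Gaussian vectors. This proves \eqref{weak}.

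\end{document}
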